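\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Renormalization for Lorenz maps of almost all combinatorial types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour of renormalization on Lorenz maps of bounded distortion, for every critical exponent $\rho>1$ and a set of combinatorial types of density one. The distortion of the renormalizations tends to zero, while the critical point escapes to the boundary, so there are no periodic points of renormalization. Universality survives in another form. For bounded sequences of these types the attractor scales superexponentially, with exponents that depend only on $\rho$ and the combinatorics, and one real number classifies the attractors up to $C^{1+\alpha}$ conjugacy.
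\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Collapsing the stable foliation in a cross-section of a geometric Lorenz flow \cite{GW} turns the return map into an interval map with two increasing branches and one jump. Near the jump the branches behave like $|x|^\rho$, where $\rho$ is a ratio of eigenvalues of the saddle. When $\rho>1$ such a \emph{Lorenz map} can be infinitely renormalizable, and since \cite{ACT} one has asked whether the small-scale geometry of its attractor is universal, as it is for quadratic unimodal maps.

The real \emph{a priori} bounds available in the literature, such as those of \cite{Gai,MW1,MW2}, concern monotone combinatorics. There are fewer than $N$ monotone types of length $N$, out of about $2^N/N$ types in all.

\medskip
\begin{quote}
\emph{We treat almost all types, for every $\rho>1$. We prove real bounds on the distortion and show that the critical point degenerates (Main Proposition), establish universal scaling and rigidity up to one modulus (Theorem A), and describe the attractor (Theorem B).}
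\end{quote}

\subsection{Background and definitions}

Fix $\rho>1$ and put $\beta=1/\rho$.

\begin{definition}
A \emph{Lorenz map} $f$ with critical point $c\in(0,1)$ equals $\phi\circ Q$ on $[0,c)$ and $\psi\circ Q$ on $(c,1]$, where
\[
Q(x)=\begin{cases}\lambda_0\bigl(1-(\frac{c-x}{c})^\rho\bigr),&x<c,\\[2pt]
1-\lambda_1\bigl(1-(\frac{x-c}{1-c})^\rho\bigr),&x>c,\end{cases}
\qquad \lambda_0,\lambda_1\in(0,1].
\]
The \emph{factors} $\phi,\psi$ are increasing $C^3$ diffeomorphisms of $[0,1]$ with non-positive Schwarzian derivative. The map is \emph{standard} if $\phi=\psi=\mathrm{id}$.
\end{definition}

The distortion of a diffeomorphism is the oscillation of the logarithm of its derivative. We write $\dist f$ for the larger of the distortions of the two factors, and set $\cK^\pi=\{f:\dist f\le\pi\}$. Nothing is assumed about the position of $c$.

Let $c_j^\pm=\lim_{x\to c^\pm}f^j(x)$. There are $A_\pm>0$ with $|f(c\pm x)-c_1^\pm|\sim A_\pm x^\rho$ as $x\downarrow0$. The \emph{asymmetry} of $f$ is
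\[
k(f)=\log(A_-/A_+),\qquad\text{and we put}\qquad\Theta(f)=1+|k(f)|.
\]
It is invariant under rescaling. For the maps in $\cK^\pi$ considered below, large $|k(f)|$ forces $c$ to be close to $0$ or $1$ (Lemma \ref{scales}).

Itineraries are written with the letter $0$ to the left of $c$ and $1$ to the right.

\begin{definition}
The map $f$ is \emph{renormalizable} if there is an interval $C=L\cup\{c\}\cup R$, with $L$ to the left and $R$ to the right of $c$, on which the first return map has two branches $f^{n_0}|_L$ and $f^{n_1}|_R$, $n_0,n_1\ge2$, and rescales to a Lorenz map $\cR f$ with $c_1^+<c<c_1^-$. The \emph{type} is the pair $w=(w_0,w_1)$ of itineraries of $L$ and $R$ up to their return. Its \emph{length} is $|w|=n_0+n_1$.
\end{definition}

Any pair of words arising in this way from a map with two continuous increasing branches is called a type. A set of types has \emph{density one} if its proportion among the types of length $N$ tends to $1$ as $N\to\infty$.

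We say that $f$ has type $\bar w=(w^{(0)},w^{(1)},\dots)$ if $\cR^nf$ is renormalizable of type $w^{(n)}$ for all $n\ge0$. The sequence is \emph{bounded} if the lengths are bounded. We denote by $[0,1]=C_0\supset C_1\supset\cdots$ the renormalization intervals of $f$, and by $\Lambda_f$ the closure of the two critical orbits.

We use the following result of Martens and de Melo \cite{MM}. Every type is realized by a map whose renormalization has two full branches, and for every $c\in(0,1)$ and every sequence of types there is a standard map with critical point $c$ and that sequence of types.

\subsection{Statement of results}

\begin{mainprop}[\emph{A priori} bounds and degeneration]
For every $\rho>1$ and $\pi>0$ there are a set $\cG$ of types of density one and a constant $C_*$ with the following property. If $f\in\cK^\pi$ is renormalizable of type $w\in\cG$ and $N=|w|$, then
\begin{gather*}
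\dist\cR f\le e^{-\sqrt N\,\Theta(f)}\le\pi,\\
\sqrt N\,\Theta(f)\le\sign(n_0-n_1)\,k(\cR f)\le C_*N\,\Theta(f).
\end{gather*}
\end{mainprop}

In particular, renormalization has no periodic point in $\cK^\pi$ whose types belong to $\cG$. The next theorem says what replaces convergence to a periodic point.

\begin{thmA}[Universal scaling and rigidity]
Let $\bar w$ be a bounded sequence in $\cG$. There are numbers $\kappa_n\ge|w^{(n)}|^{1/2}$, depending only on $\rho$ and $\bar w$, such that for every $f\in\cK^\pi$ of type $\bar w$ the limit
\[
m(f)=\lim_{n\to\infty}\frac{|k(\cR^nf)|}{\kappa_1\cdots\kappa_{n-1}}
\]
exists and is positive. For two such maps $f,g$, let $H:\Lambda_f\to\Lambda_g$ be the increasing homeomorphism matching the critical orbits. The following are equivalent:
\begin{itemize}
\item[1)] $m(f)=m(g)$;
\item[2)] $H$ is bi-Lipschitz;
\item[3)] $H$ is $C^{1+\alpha}$ in the sense of Whitney for some $\alpha>0$, with positive derivative.
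\end{itemize}
The modulus $m$ takes arbitrarily large values. If $\bar w$ is constant, then all $\kappa_n$ equal one number $\kappa$, and for every $f\in\cK^\pi$ of type $\bar w$,
\[
\lim_{n\to\infty}\frac{\log|C_{n+1}|}{\log|C_n|}=\kappa .
\]
\end{thmA}

\begin{thmB}[Cantor attractors]
Let $f\in\cK^\pi$ have type $\bar w$, an arbitrary sequence in $\cG$. Then:
\begin{itemize}
\item[1)] $\Lambda_f$ is a Cantor set of Hausdorff dimension zero;
\item[2)] Lebesgue almost every point of $[c_1^+,c_1^-]$ is attracted to $\Lambda_f$;
\item[3)] the preimages of $c$ are dense in $[c_1^+,c_1^-]$, so this interval contains no wandering interval.
\end{itemize}
\end{thmB}

Martens and de Melo \cite[Conjecture 1.16]{MM} expected Lorenz renormalization to follow the unimodal pattern, with compact orbits for bounded types and a periodic point for every periodic type. Fixed points were then constructed in \cite{Win1,GaiWin}. Compact invariant sets for certain ranges of monotone types were constructed by Martens and Winckler \cite{MW1} and by Gaidashev \cite{Gai}. Gaidashev and Gorbovickis \cite{GG} derived complex bounds for bounded types, assuming real ones.

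The closest earlier work is \cite{MW2}. There Martens and Winckler discovered that for long monotone types the critical point can escape to the boundary. They found a fixed point in the same topological class, and conjectured that the degenerating maps split into rigidity classes of codimension one. Winckler's conjecture \cite{Win2} predicts a fixed point for every type. The Main Proposition shows that for almost every type there is none in $\cK^\pi$, and that every map degenerates. Theorem A is an analogue, for almost every type, of the classification conjectured in \cite{MW2}. Superexponential scaling governed by finitely many moduli was found earlier for circle maps with a flat interval \cite{MP} and for strongly asymmetric period doubling \cite{KvS}, and these results are the model for the form of Theorem A.

Three limitations should be stated. The bound $\pi$ on the initial distortion is arbitrary, but $\cG$ depends on it, so we do not exclude a fixed point whose distortion is large compared with its type. The exceptional set of density zero contains the monotone types, and we say nothing about it. Finally, we do not prove that the level sets of $m$ are manifolds.

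The proof starts from the identity $k(\cR f)=k(f)+S_0-S_1$, where $S_0,S_1$ are the sums of $\log Df$ along the two critical orbits. For a typical type these sums obey a law of large numbers with a common mean comparable to $\Theta(f)$, uniformly in $f$, while $n_0$ and $n_1$ differ by a definite proportion of $N$. This gives the Main Proposition. For large asymmetry we then show that the postcritical geometry is determined by $k$, with errors that stay small in logarithmic scale. A theorem of Miller on power functions makes this geometry asymptotically monomial, and Theorem A follows.

\section{Preliminaries}

\subsection{The Koebe Principle}

Let $\Psi$ be an increasing diffeomorphism on an interval $T$, with non-negative Schwarzian derivative. Suppose that $y,y'\in T$ are at distance at least $\eta$ from $\partial T$. Then
\begin{equation}\label{koebe}
\Bigl|\log\frac{\Psi'(y)}{\Psi'(y')}\Bigr|\le2\log\Bigl(1+\frac{|y-y'|}{\eta}\Bigr),
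\qquad \Psi'(y)\le\frac{|\Psi(T)|}{\eta}.
\end{equation}
The first inequality is the Koebe Principle \cite[Chapter IV]{dMvS}, and the second follows from the convexity of $\Psi'$. Both apply to inverse branches of iterates of $f$, and to their compositions with $\phi^{-1}$ or $\psi^{-1}$.

For a block $B$ of $m$ letters, let $I_B$ be the interval of points whose itinerary begins with $B$. Put $T_B=f^m(I_B)$, and let $\Psi_B:T_B\to I_B$ be the inverse branch. The next lemma is standard; compare \cite{MM,MW2}.

\begin{lemma}\label{ends}
If $B$ contains the letter $0$, the right endpoint of $T_B$ is a point $c_j^-$ such that the last $j$ letters of $B$ are the first $j$ letters of the itinerary of $c^-$. Otherwise it is the right fixed endpoint of the domain of $f$.

If $B$ is the itinerary of a point up to its first entry into the interior of a renormalization interval $C$, then $j<n_0$. The symmetric statements hold on the left. In particular, $T_B$ then contains the interior of $C$.
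\end{lemma}

\begin{proof}
The first claim follows by induction on the length of $B$. For the second, suppose $j\ge n_0$, and let $x$ be the point of the orbit $j$ steps before the entry. Its itinerary begins with $w_0$. The point $f^{n_0}(x)$ lies in the interior of $C$ if $j=n_0$, and to the right of $c$ if $j>n_0$. Now $f^{n_0}$ is increasing on $I_{w_0}$ and fixes the left endpoint of $C$. Hence $x$ is already in the interior of $C$, a contradiction.
\end{proof}

\subsection{Distortion and normalization}

Reflection in the interval exchanges the letters and changes the sign of $k$. All our hypotheses are symmetric, so when studying one map we assume $k\ge0$. We use the affine coordinate in which $c=0$ and $A_+=1$, and write
\[
K=K_0=A_-=e^k\ge1,\qquad K_1=1,\qquad u=c_1^-,\qquad v=-c_1^+ .
\]
The domain becomes an interval $[p,q]$. For $x,x'$ on side $i$ of $0$, up to factors $e^{\pm\dist f}$,
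\begin{equation}\label{power}
|f(x)-f(x')|=K_i\bigl||x|^\rho-|x'|^\rho\bigr|,\qquad Df(x)=\rho K_i|x|^{\rho-1}.
\end{equation}
One of the points may be $0^\pm$. Until Section \ref{sec:rigid}, the positive constants $C,c$ and those implicit in $\lesssim$ and $\asymp$ depend only on $\rho$ and $\pi$. (From now on the critical point is $0$, and the interval $C$ is recognizable from the context.)

\begin{lemma}\label{scales}
Let $f\in\cK^\pi$, and let the itineraries of $0^-$ and $0^+$ begin with $011$ and $100$. Then
\[
q\asymp1,\qquad e^{-C\Theta}\le v\le|p|\lesssim K^{-\beta},\qquad u\gtrsim v^\beta,\qquad Df\le e^{C\Theta}.
\]
If $x\ne0$ and $xf(x)\ge0$, then $|x|\ge e^{-C\Theta}$. If $K$ is large, then $|p|\asymp v$ and $K|p|^{\rho-1}\asymp u/v\gtrsim v^{\beta-1}$.
\end{lemma}

\begin{proof}
By \eqref{power}, $q^\rho\asymp q+v$ and $K|p|^\rho\asymp u+|p|$. As $u\le q$ and $v\le|p|$, the larger of $q$ and $|p|$ is bounded. Hence $q\asymp1$, $|p|\lesssim K^{-\beta}$ and $Df\lesssim K$.

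If $y>0$ and $f(y)\ge0$, then $y^\rho\gtrsim v$. If $x<0$ and $f(x)\le0$, then $K|x|^\rho\gtrsim u$. Taking $y=u$ and $x=-v$ gives $Kv^\rho\gtrsim u\gtrsim v^\beta$, and all the lower bounds follow.

For large $K$, the quantity $K|p|^{\rho-1}\ge Kv^{\rho-1}\gtrsim v^{\beta-1}$ is large. Therefore $K|p|^\rho\asymp u\lesssim Kv^\rho$.
\end{proof}

\subsection{Typical combinatorics}

Let $W=(W_t)_{t\in\mathbb Z/N}$ be a cyclic word with distinct rotations. Number it so that the lexicographically largest rotation beginning with $0$ starts at position $0$. Let the smallest rotation beginning with $1$ start at position $n_0$. Cutting at these two \emph{special} positions gives words $w_0,w_1$ of lengths $n_0$ and $n_1=N-n_0$. Put
\[
h=\lfloor0.9\log_2N\rfloor,\qquad\ell=\lceil3\log_2N\rceil .
\]
A position is \emph{exceptional} if its letter is followed by at least $h$ consecutive copies of the other letter.

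\begin{definition}
The word $W$, or the pair $(w_0,w_1)$, is \emph{$\delta$-typical} if the following hold.
\begin{itemize}
\item[T1.] For every block $B$ of length at most $\ell$ and every interval $J$ of positions, the number of occurrences of $B$ starting in $J$ differs from $2^{-|B|}|J|$ by at most $N^{3/4}$.
\item[T2.] No block of length $\ell$ occurs twice.
\item[T3.] Distinct exceptional positions are at least $N^{1/3}$ apart, and each letter has a run of length at least $h+3$.
\item[T4.] $\min(n_0,n_1,|n_0-n_1|)\ge\delta N$.
\end{itemize}
\end{definition}

We always assume that $N$ is large in terms of $\delta$, $\rho$ and $\pi$. The special positions are exceptional: $w_0$ begins with $01^a0$ and $w_1$ with $10^b1$, where $a,b\ge h+3$.

For a non-special position $s$, let $\mu(s)$ be the length of the longest common prefix of the rotation at $s$ and the rotation at the special position with the same letter. Then $1\le\mu(s)<\ell$. If $s$ is not exceptional, $\mu(s)-1<h$ is the number of consecutive opposite letters following $s$. If $s$ is exceptional, $\mu(s)>h$. By T1, for fixed $j$,
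\begin{equation}\label{moments}
\sum_s\mu(s)^2\le CN,\qquad\sum_{\mu(s)>j}\mu(s)\le Cj2^{-j}N+o(N).
\end{equation}

\begin{lemma}\label{density}
For large $N$, every $\delta$-typical pair is a type, and these pairs form a proportion at least $1-4\delta$ of all types of length $N$.
\end{lemma}

\begin{proof}
\emph{1) Realization.} Take the suffix of $w_0$ or $w_1$ starting at a non-special position $s$, and follow it by $w_0^\infty$ or $w_1^\infty$. We claim that the resulting sequence lies outside $[w_0^\infty,w_1^\infty]$.

Say $W_s=0$. If the suffix is longer than $\mu(s)$, the sequence is smaller than $w_0^\infty$ by the choice of position $0$. Otherwise $s$ is within $\ell$ of a special position, and so is not exceptional. The suffix is then $01^j$ with $j<h$, and it is followed by $01$ or $10$. Since $a>h$, the sequence is again smaller than $w_0^\infty$.

Identify sequences with binary expansions, and let $\sigma$ be the doubling map. Change $\sigma$ so that it is affine from $[w_0^\infty,\frac12]$ onto $[\sigma(w_0^\infty),\sigma(w_0w_1^\infty)]$, and symmetrically on $[\frac12,w_1^\infty]$. By the claim, the new map is renormalizable of type $(w_0,w_1)$.

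\smallskip
\emph{2) Counting.} Given any type, take a map whose renormalization is full. The period two orbit of the renormalization is a cycle of $f$ with cyclic word $w_0w_1$. Its only points in $C$ correspond to the positions $0$ and $n_0$, which are therefore the special positions. So types inject into cyclic words with distinct rotations. It remains to estimate the probability that $N$ independent fair letters, read cyclically, satisfy T1--T4.

Condition T1 fails with probability $o(1)$, by the bounded differences inequality and a union bound over polynomially many pairs $(B,J)$. Condition T2 fails with probability at most $N^22^{-\ell}$. The first part of T3 fails with probability $O(N^{4/3}2^{-2h})=o(1)$. The second part holds with probability $1-o(1)$, as one sees from $\lfloor N/(h+3)\rfloor$ disjoint windows.

For T4, cut the word into pieces of length $\lfloor N^{1/3}\rfloor$ and a shorter remainder. Permute the full pieces by an independent uniform permutation; this preserves the distribution. With probability $1-o(1)$, both the original and the permuted word satisfy T2 and T3, and neither has an exceptional position in the remainder or within $\ell$ of a cut. Indeed, the expected number of such positions is $O(N^{2/3}\ell\,2^{-h})$. In that event the special positions lie in two different pieces and move with them. Hence $n_0/N$ is asymptotically uniform on $(0,1)$, and T4 has limiting probability at least $1-3\delta$.
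\end{proof}

A typical type is not a composition of shorter types, so it does not matter whether compositions are counted. Indeed, a composition is a concatenation of two words of length at least two, each used at least twice \cite[Lemma 3.2]{MM}. By T2 they are shorter than $\ell$. Then only $O(\ell\,2^{m/2})$ blocks of length $m=\lfloor\frac15\log_2N\rfloor$ occur, contrary to T1.

\section{Estimates for Lorenz maps with typical combinatorics}

Throughout this section $f\in\cK^\pi$ is normalized and renormalizable of a $\delta$-typical type. For non-special positions put
\[
x_t=c_t^-\quad(0<t<n_0),\qquad x_{n_0+t}=c_t^+\quad(0<t<n_1).
\]
The critical itineraries begin with $w_0w_1$ and $w_1w_0$. Hence the itinerary of $x_t$ agrees with the rotation of $W$ at $t$ for at least $\delta N$ letters. Let
\[
S_0=\sum_{0<t<n_0}\log Df(x_t),\qquad S_1=\sum_{n_0<t<N}\log Df(x_t).
\]
The goal is Lemma \ref{lln}, a law of large numbers for $S_0$ and $S_1$ which is uniform in the asymmetry. We first bound the recurrence of the critical orbits.

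\begin{lemma}\label{recurrence}
Let $s$ be non-special, and let $0^\pm$ be the critical point on the side of $x_s$. Then
\[
|f^i(x_s)-f^i(0^\pm)|\ge e^{-C\Theta\mu(s)}\qquad(0\le i\le\mu(s)).
\]
In particular, $|x_s|\ge e^{-C\Theta\mu(s)}$ and $|\log Df(x_s)|\le C\Theta\mu(s)$.
\end{lemma}

\begin{proof}
The two orbits are on the same side before time $\mu=\mu(s)$, and on opposite sides at time $\mu$. As $Df\le e^{C\Theta}$, it suffices to show $|c_\mu^\pm|\ge e^{-C\Theta\mu}$.

If $s$ is not exceptional, then $\mu\le h$, so $c^\pm_\mu$ and its image are on the same side, and Lemma \ref{scales} applies. If $s$ is exceptional, then $h<\mu<\ell$, so $c_\mu^\pm$ is at a non-exceptional position by T3. The first case gives $|c_\mu^\pm|\ge e^{-C\Theta h}$.
\end{proof}

Next we show that a strongly asymmetric map expands at a rate proportional to $\Theta$.

\begin{lemma}\label{strong}
There are $c>0$ and $\Theta_*$, depending only on $\rho$ and $\pi$, such that $S_0+S_1\ge cN\Theta$ whenever $\Theta\ge\Theta_*$.
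\end{lemma}

\begin{proof}
We measure derivatives in the metric $dx/(x-p)$. Put
\[
G(x)=\log\frac{Df(x)\,(x-p)}{f(x)-p}.
\]
A point of $C$ is positive or has a non-negative image, so its distance from $p$ is at least $e^{-C\Theta}$. Telescoping gives $S_0+S_1\ge\sum_tG(x_t)-C\Theta$.

By \eqref{power} and Lemma \ref{scales}, for $x<0<y$ and large $\Theta$,
\begin{align}
f(x)-p&\asymp(u/v)(x-p),\label{nearp}\\
G(x)&=(\rho-1)\log\frac{|x|}{|p|}+O(1),\notag\\
G(y)&=\log\frac{y-p}{y}+\log\frac{f(y)+v}{f(y)-p}+O(1).\notag
\end{align}
Since $f(y)+v\asymp y^\rho$, Lemma \ref{recurrence} gives $G(x_t)\ge-C\Theta\mu(t)$ for every $t$.

Choose $j_1$ with $1+(j_1-1)(1-\beta)\ge2\rho+1$, and let $j_0>j_1$ be fixed. We improve the last bound when $\mu(t)\le j_0$ and $\Theta$ is large in terms of $j_0$. Note that $v$ is then small.

\emph{Left points.} Let $x=x_t<0$. Applying $y^\rho\asymp f(y)+v$ backwards along a run of ones gives $f(x)\lesssim v^{\beta^{j_0}}$ and $u\gtrsim v^{\beta^{j_0+1}}$. Thus $f(x)\le u/2$, so $|x|\asymp|p|$ and $G(x)\ge-C$.

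\emph{Right points.} Let $y=x_t>0$. If $f(y)>0$, then $(f(y)+v)/(f(y)-p)\ge v/|p|\gtrsim1$. Otherwise $y$ is followed by $j<j_0$ zeros. Then $f^{j+1}(y)>0$, while $c^+_{j+2}<0$. By \eqref{nearp},
\[
\frac{c_1^+-p}{f(y)-p}\le C^j\,\frac{c^+_{j+1}-p}{|p|}\le C^{j+1}\frac vu\le\frac12 .
\]
In both cases $G(y)\ge\log\frac{y-p}{y}-C\ge-C$.

\emph{The gain.} If $y$ is followed by exactly $j_1$ zeros, then \eqref{nearp} gives
\[
y^\rho\lesssim f(y)-p\lesssim C^{j_1}v\,(v/u)^{j_1-1}\lesssim v^{2\rho+1}.
\]
Hence $y\le v^2$, and $G(y)\ge\log(1/v)-C\ge\beta\Theta/2$. By T1 there are at least $2^{-j_1-3}N$ such positions.

The constants $C$ do not depend on $j_0$. Together with \eqref{moments}, this yields
\[
S_0+S_1\ge\bigl(2^{-j_1-4}\beta-Cj_02^{-j_0}-o(1)\bigr)N\Theta-CN.
\]
Choose $j_0$ large, and then $\Theta_*$.
\end{proof}

\begin{lemma}\label{lln}
There is $c>0$, depending only on $\rho$ and $\pi$, such that for large $N$
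\[
S_0,\ S_1,\ \sign(n_0-n_1)(S_0-S_1)\ \ge\ c\,\delta N\Theta,
\qquad |S_0|+|S_1|\le CN\Theta.
\]
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{recurrence} and \eqref{moments}. For the lower bounds, fix an integer $m$, to be chosen independently of $N$. Put
\[
\nu(t)=\max\{\mu(s):s\text{ non-special},\ s<t\le s+\mu(s)\}.
\]
By \eqref{moments}, $\sum_t\nu(t)\le CN$. Let $\mathcal T_i$ be the set of positions $t$ of $w_i$ for which $[t-2\ell,t+m]$ contains no special position. Let $B(t)$ be the block of length $m$ starting at $t$.

For $t\in\mathcal T_0\cup\mathcal T_1$ we claim that
\begin{equation}\label{inside}
x_{t+m}\text{ is at distance at least }e^{-C\Theta\nu(t+m)}\text{ from }\partial T_{B(t)}.
\end{equation}
Extend $B(t)$ to the left until it has length $\ell+1$. This can only shrink $T_B$, and by T2 the block now contains both letters. By Lemma \ref{ends}, each endpoint of $T_B$ is a point $c_j^\pm$ with $\mu(t+m-j)\ge j$. Lemma \ref{recurrence}, applied to $s=t+m-j$ and $i=j$, proves \eqref{inside}.

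Every block $B$ of length $m$ occurs. Choose an occurrence $t_B\in\mathcal T_0\cup\mathcal T_1$ which minimizes $\nu(t+m)$, and define
\[
F(B)=\log Df^m(x_{t_B}),\qquad\chi=\frac1m\,2^{-m}\sum_BF(B).
\]
By \eqref{inside} and \eqref{koebe},
\[
|\log Df^m(x_t)-F(B(t))|\le C\Theta\,\nu(t+m).
\]
Sum this over $t\in\mathcal T_i$. The sum of the terms $\log Df^m(x_t)$ is $mS_i+O(m\Theta\ell^2)$. By T1, each $B$ occurs $2^{-m}n_i+O(N^{3/4})$ times, and $|F(B)|\le Cm\Theta\ell$. Hence, for large $N$,
\begin{equation}\label{mean}
|S_i-n_i\chi|\le CN\Theta/m,\qquad i=0,1.
\end{equation}

It remains to bound $\chi$ from below. The second inequality in \eqref{koebe} gives
\[
F(B)\ge-\log|I_B|-C\Theta\,\nu(t_B+m).
\]
The mean of $\nu(t_B+m)$ over $B$ is bounded, by T1 and the choice of $t_B$. The intervals $I_B$ are disjoint and have bounded total length. Jensen's inequality therefore gives $\chi\ge\log2-C\Theta/m$.

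If $\Theta\ge\Theta_*$, then Lemma \ref{strong} and \eqref{mean} give $\chi\ge(c-C/m)\Theta$ instead. So for all large $m$ we have $\chi\ge c'\Theta$ in both cases, with $c'$ independent of $m$. Take $m$ to be a large multiple of $1/\delta$, and combine \eqref{mean} with T4.
\end{proof}

\section{\emph{A priori} bounds}

For a non-special position $t$, let $U_t=\Psi_B(C)$, where $B$ is the suffix of $w_0$ or $w_1$ starting at $t$. This interval contains $x_t$. Put $U_0=U_{n_0}=C$. Two of these intervals may coincide, because $w_0$ and $w_1$ may have a common suffix.

\begin{prop}\label{step}
Let $f\in\cK^\pi$ be renormalizable of a $\delta$-typical type of sufficiently large length $N$. Then the inequalities of the Main Proposition hold. Moreover, in the normalized coordinate and with $\eta=e^{-C\Theta\ell}$:
\begin{itemize}
\item[1)] $|C|\le e^{-3\sqrt N\Theta}$, and $(-\eta,\eta)\subset[p,q]$ contains no $x_t$;
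\item[2)] every $U_t$ has length at most $e^{-2\sqrt N\Theta}$, and distinct intervals $U_s,U_t$ are at distance at least $e^{-C\Theta\ell}$.
\end{itemize}
\end{prop}

\begin{proof}
By the chain rule, the coefficients $A_-$ and $A_+$ of the first return map are
\begin{equation}\label{coeffs}
\alpha_0=Ke^{S_0},\qquad\alpha_1=e^{S_1}.
\end{equation}
Thus $k(\cR f)=k+S_0-S_1$, and the bounds on $k(\cR f)$ follow from Lemma \ref{lln}.

Let $B$ be $w_0$ without its first letter. The left factor of $\cR f$ is a rescaling of the inverse of $\phi^{-1}\circ\Psi_B|_C$. By Lemma \ref{ends}, each endpoint of $T_B$ is a point $c_j^\pm$ with $j\le\mu(n_0-j)<\ell$. The position $n_0-j$ is not exceptional by T3, so $j\le h$.

Let $z_i^-$ and $z_i^+$ be the $i$th preimages of $0$ under the left and the right branch. Since $a,b\ge h+3$, we have $T_B\supset[z_2^-,z_2^+]$. On the other hand $C\subset[z_1^-,z_1^+]$. By Lemma \ref{scales},
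\[
|z_2^\pm-z_1^\pm|\ge|z_1^\pm|/\sup Df\ge e^{-C\Theta}.
\]
The same holds for $w_1$. So \eqref{koebe} gives
\begin{equation}\label{distbound}
\dist\cR f\le2\log(1+e^{C\Theta}|C|)\le C\Theta .
\end{equation}
The images of $L$ and $R$ under the return map lie in $C$. Hence $\alpha_0|L|^\rho$ and $\alpha_1|R|^\rho$ are at most $e^{C\Theta}|C|$. Applying this to the longer of $L$ and $R$, we get
\[
|C|^{\rho-1}\le e^{C\Theta-\min(S_0,S_1)},\qquad\text{so}\qquad|C|\le e^{-c\delta N\Theta}.
\]
Together with Lemmas \ref{scales} and \ref{recurrence}, this proves 1). Substituting it into \eqref{distbound} gives the bound on $\dist\cR f$.

By Lemma \ref{ends} and 1), the inverse branch defining $U_t$ is defined on $(-\eta,\eta)$. The bound on $|U_t|$ follows from \eqref{koebe}.

Finally, let $U_s\ne U_t$. Iterate $x_s$ and $x_t$ until they lie on different sides or one of them enters $C$. By T2 this takes at most $\ell$ steps, and they do not enter $C$ together. At that moment their distance is at least $\eta/2$. Since $Df\le e^{C\Theta}$, this proves 2). If one of the positions is special, 2) is immediate from 1).
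\end{proof}

\begin{proof}[Proof of the Main Proposition]
For each integer $j\ge5$, choose a length beyond which Lemma \ref{density} and Proposition \ref{step} hold with $\delta=1/j$. Take it also beyond the threshold in Lemma \ref{stable} below, which depends only on $\rho$. Let $\cG$ consist of the $(1/j)$-typical types beyond this length, for all $j$. It has density one by Lemma \ref{density}.
\end{proof}

\begin{cor}\label{iterate}
Let $f\in\cK^\pi$ have type $\bar w$ with entries in $\cG$. Put
\[
N_n=|w^{(n)}|,\qquad Z_n=N_0\cdots N_{n-1},\qquad\Theta_n=\Theta(\cR^nf).
\]
Then $\cR^nf\in\cK^\pi$ and $\Theta_n\ge\sqrt{Z_n}$. Every inverse branch of the first entry map of $f$ to $C_{n+1}$ has distortion at most $e^{-\sqrt{N_n}\Theta_n}$ on $C_{n+1}$, and maps it to an interval of length at most $e^{-\sqrt{N_n}\Theta_n}$.
\end{cor}

\begin{proof}
The first claims follow by induction. Apply Lemma \ref{ends} to $f$ and $C_{n+1}$. The endpoints of the domain of an inverse branch are fixed endpoints of $f$, or points of the critical orbits before their return to $C_{n+1}$. Those lying in $C_n$ are points $x_t$ of $\cR^nf$. Hence the domain contains the interval $(-\eta,\eta)$ in the normalized coordinate of $\cR^nf$. Now use \eqref{koebe} and Proposition \ref{step}.
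\end{proof}

We call \emph{intervals of level $n$} the interval $C_n$ and its pullbacks along the two critical orbits up to their first return. There are at most $Z_n$ of them, they cover $\Lambda_f$, and their lengths tend to zero. Their order and nesting depend only on $\bar w$. This defines the homeomorphism $H$ of Theorem A.

\section{Universal scaling and rigidity}\label{sec:rigid}

\subsection{Postcritical configurations}

Fix $w\in\cG$, and let $f\in\cK^\pi$ be normalized and renormalizable of type $w$. Let $\hat x_t$ be the point of $U_t$ which is sent to $0$ on entering $C$. In particular $\hat x_0=\hat x_{n_0}=0$. The order of these points, including coincidences, depends only on $w$.

\begin{definition}
A \emph{$(K,\eps)$-configuration} is a vector $(x_t)_{t\in\mathbb Z/N}$ with $x_0=x_{n_0}=0$, ordered like $(\hat x_t)$, such that
\begin{equation}\label{config}
e^{-\eps}\le\frac{|x_{s+1}-x_{t+1}|}{K_i\bigl||x_s|^\rho-|x_t|^\rho\bigr|}\le e^{\eps}
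\end{equation}
whenever $W_s=W_t=i$ and $x_s\ne x_t$. Here $K_0=K$ and $K_1=1$.
\end{definition}

By \eqref{power} and Proposition \ref{step}, the vector $(\hat x_t)$ is a $(K,\eps)$-configuration with
\begin{equation}\label{error}
\eps=\dist f+e^{-\sqrt N\Theta}.
\end{equation}
The second term accounts for replacing the critical values by $\hat x_1$ and $\hat x_{n_0+1}$.

The distances in a configuration spread over many powers of $K$. The next lemma says that they are nevertheless determined by $K$, with a relative error that does not grow as $K\to\infty$.

\begin{lemma}\label{stable}
Let $N$ be large in terms of $\rho$. There are constants $K_w$ and $C_w$ such that, for $K\ge K_w$ and $\eps\le1$, any two $(K,\eps)$-configurations $x,\tilde x$ satisfy
\[
d(s,t):=\Bigl|\log\frac{x_s-x_t}{\tilde x_s-\tilde x_t}\Bigr|\le C_w\,\eps\qquad\text{whenever }x_s\ne x_t .
\]
\end{lemma}

\begin{proof}
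In this proof $C$ depends only on $\rho$. Put $d(s)=d(s,0)$, with $d(s)=0$ at special positions, and let $M=\max_sd(s)$. Write $u=x_1$ and $v=-x_{n_0+1}$. Taking one position in \eqref{config} to be special gives, up to factors $e^{\pm\eps}$,
\begin{equation}\label{single}
K|x_s|^\rho=u-x_{s+1}\quad(x_s<0),\qquad x_s^\rho=x_{s+1}+v\quad(x_s>0).
\end{equation}

We record two rules. If $x_s$ and $x_t$ are on opposite sides of $0$, or one of them is $0$, then $d(s,t)\le\max(d(s),d(t))$. If they are distinct, non-zero and on the same side, then
\begin{equation}\label{pair}
d(s,t)\le d(s+1,t+1)+(\rho-1)\max(d(s),d(t))+2\eps .
\end{equation}
Indeed, $(\xi^\rho-\xi'^\rho)/(\xi-\xi')$ is increasing in each variable and homogeneous of degree $\rho-1$. Its logarithm is therefore $(\rho-1)$-Lipschitz in $(\log\xi,\log\xi')$ for the maximum norm.

\smallskip
\emph{1) Non-exceptional left points.} As in Lemma \ref{scales}, \eqref{single} gives $u\lesssim1$ and $v\lesssim K^{-\beta}$. Going backwards along runs of ones, it also gives:
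\begin{itemize}
\item $u\gtrsim v^{\beta^{a-1}}$;
\item $x_t\gtrsim v^\beta$ for $1\le t\le a-1$;
\item $|x_{s+1}|\lesssim v^{\beta^{h-1}}$ if $x_s<0$ and $s$ is not exceptional.
\end{itemize}
Put $\gamma=\beta^h$. For large $K$, both configurations thus satisfy $v/x_t\le\gamma$ and $|x_{s+1}|/u\le\gamma$ for these $t$ and $s$.

It follows from \eqref{single} that
\[
\rho\,d(t)\le d(t+1)+2\gamma M+2\eps\qquad(1\le t\le a-2).
\]
Hence $d(1)\le\beta^{a-2}M+C(\gamma M+\eps)$. Also $\rho\,d(s)\le d(1)+4\gamma M+2\eps$ for non-exceptional $s$ with $x_s<0$. For all such $s$ we conclude that
\begin{equation}\label{left}
d(s)\le\zeta:=C(\gamma M+\eps).
\end{equation}
This includes the positions $n_0+1,\dots,n_0+h$.

\smallskip
\emph{2) Non-exceptional right points.} Let $x_s>0$, with $s$ not exceptional, and let $s'\le s+h$ be the next position with $x_{s'}\ge0$. By \eqref{single}, $\rho\,d(s)\le d(s+1,n_0+1)+2\eps$. Apply \eqref{pair} to the pairs $(s+i,n_0+i)$ until $s+i=s'$, and then apply the first rule. This gives
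\begin{equation}\label{right}
d(s)\le\beta\,d(s')+Ch\max\Bigl(\zeta,\ \max_{s<t<s'}d(t)\Bigr).
\end{equation}

Call $s$ \emph{quiet} if every exceptional position in $[s,s+N^{1/4}]$ is special. Starting from a quiet right point, we can iterate \eqref{right}, with the last maximum equal to $\zeta$, either until we reach a special position or at least $N^{1/4}/h-1\ge h$ times. As $\beta^hM\le\zeta$, we obtain
\begin{equation}\label{quiet}
d(s)\le Ch\zeta\qquad\text{for all quiet }s.
\end{equation}

\smallskip
\emph{3) Exceptional points.} Let $s$ be exceptional and non-special, and let $e$ be the special position with the same letter. By T3, the positions $s+i$ and $e+i$ with $1\le i\le\mu(s)<\ell$ are quiet and non-special. At $i=\mu(s)$ the two points are on opposite sides. By \eqref{single}, \eqref{pair} and \eqref{quiet},
\[
d(s)\le C\ell h\zeta\le Ch^2\zeta .
\]

\smallskip
\emph{4) Conclusion.} All left points and all exceptional points now satisfy $d\le Ch^2\zeta$. Since $\beta<1$, inequality \eqref{right} gives $d\le Ch^3\zeta$ for the remaining points. Thus
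\[
M\le Ch^3(\beta^hM+\eps).
\]
For large $N$ we have $Ch^3\beta^h\le\frac12$, so $M\le Ch^3\eps$.

Any two distinct points reach, in at most $N$ steps, a pair to which the first rule applies. So \eqref{pair} gives the lemma.
\end{proof}

To find the dependence on $K$, we use Miller's theorems \cite{Mil1,Mil2}. The real field with the function $t\mapsto t^\rho$ is o-minimal and polynomially bounded. Consequently, every positive function definable in it on a half-line has the form
\begin{equation}\label{miller}
AK^r\bigl(1+O(K^{-\theta})\bigr)\qquad(K\to\infty),
\end{equation}
with $A>0$, $r\in\mathbb R$ and $\theta>0$. More precisely, Miller gives the leading term, with $K^r$ definable. The error term follows by applying this again to the relative error. We also use definable choice: a definable family of non-empty sets has a definable section \cite[Chapter 6]{vdD}.

\begin{prop}\label{monomial}
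There are $\theta>0$ and real numbers $r_{st},b_{st}$, depending only on $w$ and $\rho$, such that every $(K,\eps)$-configuration with $K$ large and $\eps\le1$ satisfies
\[
\log|x_s-x_t|=r_{st}\log K+b_{st}+O(\eps+K^{-\theta})\qquad\text{whenever }x_s\ne x_t .
\]
\end{prop}

\begin{proof}
The set of triples $(K,E,x)$ such that $E\ge1$ and $x$ is a $(K,\log E)$-configuration is definable. Take standard maps of type $w$ whose critical point tends to the left endpoint. Their asymmetry tends to $+\infty$, since $\lambda_0$ exceeds the critical point. By \eqref{error}, they provide configurations with $K\to\infty$ and $E\to1$.

By o-minimality, configurations therefore exist for all large $K$. Let $E_*(K)$ be the infimum of the admissible $E$. By \eqref{miller}, $E_*(K)-1+1/K=O(K^{-\theta})$ for some $\theta>0$. Choose definably a configuration $x(K)$ with $E=E_*(K)+1/K$. Its non-zero distances have the form \eqref{miller}. Lemma \ref{stable} compares any other configuration with $x(K)$.
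\end{proof}

\subsection{Proof of Theorem A}

Constants may now depend on $\bar w$. Let $k_n=k(\cR^nf)$ and $\eps_n=e^{-\theta|k_n|}$, where $\theta>0$ is small.

For $n\ge1$, the sign of $k_n$ is determined by $w^{(n-1)}$. Since $|k_n|\le C\Theta_{n-1}$, the Main Proposition gives $\dist\cR^nf=O(\eps_n)$. By Corollary \ref{iterate}, the inverse branches of the first entry map to $C_n$ also have distortion $O(\eps_n)$. Proposition \ref{monomial} applies to $\cR^nf$, reflected if $k_n<0$, for all large $n$.

Call a sequence of real numbers attached to $f$ \emph{affine} if its $n$th term is
\[
r_n|k_n|+b_n+O(\eps_n),
\]
where $r_n,b_n$ depend only on $\bar w$ and $n$ and take finitely many values. By Propositions \ref{step} and \ref{monomial}, the following quantities for $\cR^nf$, in its normalized coordinate, are affine:
\begin{itemize}
\item the logarithm of the distance between points of two distinct intervals $U_s,U_t$;
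\item the logarithm of the derivative of $\cR^nf$ at any point of $U_t\ne C$, by \eqref{power};
\item the sums $S_0$ and $S_1$.
\end{itemize}
Let $\sigma_n$ be the length, in the original coordinate, of the unit of the normalized coordinate of $\cR^nf$. Then $\sigma_n\asymp|C_n|$ by Lemma \ref{scales}. By \eqref{coeffs},
\[
\sigma_{n+1}/\sigma_n=\min(\alpha_0,\alpha_1)^{-1/(\rho-1)} .
\]
The type $w^{(n)}$ determines which coefficient is smaller, so $\log(\sigma_{n+1}/\sigma_n)$ is affine too.

\smallskip
\emph{1) The modulus.} By \eqref{coeffs},
\[
|k_{n+1}|=\kappa_n|k_n|+b_n+O(\eps_n).
\]
Here $\kappa_n$ and $b_n$ depend only on $w^{(n)}$ and the sign of $k_n$. The Main Proposition gives $\kappa_n\ge\sqrt{N_n}$. Put $P_n=\kappa_1\cdots\kappa_{n-1}$. Dividing by $P_{n+1}$ and summing, we find that $m(f)=\lim|k_n|/P_n$ exists, and that
\begin{equation}\label{modulus}
|k_n|=m(f)P_n-\sum_{j\ge n}\frac{b_jP_n}{P_{j+1}}+O(\eps_n).
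\end{equation}
The sum is bounded and does not depend on $f$. As $|k_n|\to\infty$, we have $m(f)>0$.

When $|k_1|$ is large, \eqref{modulus} holds from $n=1$ on, and gives $m(f)=|k_1|+O(1)$. Standard maps of type $\bar w$ with critical point near an endpoint thus have arbitrarily large modulus.

For constant $\bar w$, we have $\log(\sigma_n/\sigma_{n+1})=A|k_n|+O(1)$, with $A>0$ by Proposition \ref{step}. Hence $\log(1/|C_n|)$ is a positive multiple of $\kappa^n$ plus $O(n)$. This proves the scaling law.

\smallskip
\emph{2) Bi-Lipschitz conjugacy implies equal moduli.} The critical point and the two critical values of the return map to $C_n$ belong to $\Lambda_f$. The ratio of the distances from these values to the critical point is $u/v$, computed for $\cR^nf$. The sequence $\log(u/v)$ is affine, and its slopes are at least $\beta(1-\beta)$ by Lemma \ref{scales}.

If $H$ is bi-Lipschitz, it follows that $|k_n(f)|-|k_n(g)|$ is bounded. By \eqref{modulus}, $m(f)=m(g)$.

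\smallskip
\emph{3) Equal moduli imply smooth conjugacy.} Suppose $m(f)=m(g)$. By \eqref{modulus}, $k_n(f)-k_n(g)=O(\eps_n)$. So corresponding affine quantities of $f$ and $g$ differ by $O(\eps_n)$.

For $x\in\Lambda_f$, let $\Psi_{n,x}$ be the inverse branch from $C_n$ onto the interval of level $n$ containing $x$. Put $D_n^f(x)=\sigma_n\Psi_{n,x}'(0)$, where $0$ is the critical point. The point $\Psi_{n,x}^{-1}(x)$ lies in one of the intervals $U_t$ of $\cR^nf$.

Up to a factor $e^{O(\eps_n)}$, the ratio $D^f_{n+1}(x)/D^f_n(x)$ equals $\sigma_{n+1}/\sigma_n$ divided by the derivative of the entry map from $U_t$ to $C$. Its logarithm is therefore affine, with coefficients depending only on the interval $U_t$. Consequently the limit
\[
J(x)=\lim_{n\to\infty}\frac{D_n^g(H(x))}{D_n^f(x)}
\]
exists and is bounded away from $0$ and $\infty$. The $n$th term differs from it by a factor $e^{O(\eps_n)}$.

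Let $x\ne y$ lie in the same interval of level $n$, but in different intervals of level $n+1$. Then
\[
|x-y|=e^{O(\eps_n)}D_n^f(x)\,|\hat x_s-\hat x_t|
\]
for some $s,t$. The same formula, with the same $s,t$, holds for $g$. Hence
\[
\frac{H(y)-H(x)}{y-x}=J(x)\bigl(1+O(\eps_n)\bigr).
\]
Since the $|k_j|$ grow geometrically,
\[
|x-y|\ge\exp\Bigl(-C\sum_{j\le n}\Theta_j\Bigr)\ge e^{-C'|k_n|}.
\]
Thus $\eps_n\le|x-y|^\alpha$ with $\alpha=\theta/C'$. Pairs that separate at one of the finitely many initial levels are a definite distance apart, so they only affect the constant. We obtain
\[
|H(y)-H(x)-J(x)(y-x)|\le C|x-y|^{1+\alpha}\qquad(x,y\in\Lambda_f).
\]
Exchanging $x$ and $y$ shows that $J$ is $\alpha$-H\"older. This is statement 3) of the theorem. It implies 2) by compactness. \qed

\section{Appendix}

\begin{proof}[Proof of Theorem B]
By Corollary \ref{iterate}, $\Lambda_f$ is covered by at most $Z_n$ intervals of level $n$, each of length at most $e^{-\sqrt{Z_n}}$. Each of them contains at least two disjoint intervals of level $n+1$ that meet $\Lambda_f$. This proves 1).

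The other two statements follow by the usual argument, as in \cite{Gai,MW1}. The map $f$ has negative Schwarzian derivative. By Singer's theorem, a non-repelling cycle in $[c_1^+,c_1^-]$ would attract a critical value. This is impossible, because both critical orbits are infinite and recurrent.

By Ma\~n\'e's theorem, the points of $[c_1^+,c_1^-]$ whose orbits avoid the interior of $C_n$ then form a hyperbolic set, which has measure zero \cite[Chapter III]{dMvS}. So almost every point enters every $C_n$. After doing so, it stays in the union of the intervals of level $n$. This proves 2).

Suppose that an open interval $I\subset[c_1^+,c_1^-]$ contains no preimage of the critical point. All its points have the same itinerary. By 2), this itinerary is not eventually periodic, so no iterate of $I$ contains an endpoint of any $C_n$. By 2) again, some iterate of $I$ meets $C_n$, and hence lies in it. Thus $I$ is contained in a domain of the first entry map to $C_n$, for every $n$. By Corollary \ref{iterate}, $|I|\le e^{-\sqrt{Z_n}}\to0$, a contradiction.
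\end{proof}

\begin{thebibliography}{99}

\bibitem{ACT} A. Arneodo, P. Coullet and C. Tresser, \emph{A possible new mechanism for the onset of turbulence}, Phys. Lett. A \textbf{81} (1981), 197--201.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{Gai} D. Gaidashev, \emph{Renormalization for Lorenz maps of monotone combinatorial types}, arXiv:1204.2504.

\bibitem{GG} D. Gaidashev and I. Gorbovickis, \emph{Complex a priori bounds for Lorenz maps}, arXiv:2002.05807.

\bibitem{GaiWin} D. Gaidashev and B. Winckler, \emph{Existence of a Lorenz renormalization fixed point of an arbitrary critical order}, Nonlinearity \textbf{25} (2012), 1819--1841.

\bibitem{GW} J. Guckenheimer and R. F. Williams, \emph{Structural stability of Lorenz attractors}, Publ. Math. IHES \textbf{50} (1979), 59--72.

\bibitem{KvS} O. Kozlovski and S. van Strien, \emph{Asymmetric unimodal maps with non-universal period-doubling scaling laws}, Comm. Math. Phys. \textbf{379} (2020), 103--143.

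\bibitem{MM} M. Martens and W. de Melo, \emph{Universal models for Lorenz maps}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 833--860. Numbering as in arXiv:math/9610222.

\bibitem{MP} M. Martens and L. Palmisano, \emph{Foliations by rigidity classes}, preprint (2017).

\bibitem{MW1} M. Martens and B. Winckler, \emph{On the hyperbolicity of Lorenz renormalization}, Comm. Math. Phys. \textbf{325} (2014), 185--257.

\bibitem{MW2} M. Martens and B. Winckler, \emph{Instability of renormalization}, arXiv:1609.04473.

\bibitem{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{Mil1} C. Miller, \emph{Expansions of the real field with power functions}, Ann. Pure Appl. Logic \textbf{68} (1994), 79--94.

\bibitem{Mil2} C. Miller, \emph{Exponentiation is hard to avoid}, Proc. Amer. Math. Soc. \textbf{122} (1994), 257--259.

\bibitem{Win1} B. Winckler, \emph{A renormalization fixed point for Lorenz maps}, Nonlinearity \textbf{23} (2010), 1291--1303.

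\bibitem{Win2} B. Winckler, \emph{The Lorenz renormalization conjecture}, arXiv:1805.01226.

\end{thebibliography}
\end{document}
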